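\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bc}{\beta_{\mathrm c}}
\newcommand{\be}{\mathbf e}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Critical equation of state for long-range quantum and classical Heisenberg ferromagnets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
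We study the Heisenberg ferromagnet on $\Z^d$, with quantum spins of any size or with classical unit spins, for couplings $J(x)\propto(L^2+|x|^2)^{-(d+\alpha)/2}$. Let $d>2\alpha$ and let $L$ be large. We prove that there is a single critical point $\bc$, that the transition is continuous, and that the magnetization obeys Landau's equation of state $h\approx(\bc-\beta)m+bm^3$ with relative error $O(L^{-d/3})$. Hence the exponents of the susceptibility, the critical isotherm and the spontaneous magnetization are $1$, $3$ and $1/2$. We also prove an averaged infrared bound. The proof uses neither Griffiths' inequalities nor reflection positivity. It is a bootstrap in the range of the interaction, closed by a Lee--Yang theorem for complex non-collinear fields.
\end{abstract}

\section{Introduction}

The equation of state relates the magnetization of a ferromagnet to the temperature and the external field. Its form near the critical point decides whether the transition is continuous and fixes the thermodynamic exponents. Above the upper critical dimension it is expected to be Landau's cubic equation, whatever the symmetry of the spins and whether or not they commute.

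For Ising spins the corresponding exponents were established in the 1980s, and the lace expansion later gave much finer information. Those proofs rest on correlation inequalities that control the truncated four-point function by two-point functions. No such control has been available for the Heisenberg model, whose symmetry group is non-abelian. The quantum ferromagnet also lacks reflection positivity. To our knowledge, the critical exponents of the Heisenberg ferromagnet on $\Z^d$, classical or quantum, have not been determined in any dimension for any summable coupling.

This paper determines them for spread-out power-law couplings. We work in the setting that Chen and Sakai \cite{CS} used for long-range self-avoiding walk, percolation and the Ising model. In place of their diagrammatic bounds we use estimates that come from the location of the zeros of the partition function.

\subsection{Models and known results}

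Let $S\in\{\frac12,1,\frac32,\dots\}\cup\{\infty\}$. For $S<\infty$, let $\sigma_x=(\sigma^1_x,\sigma^2_x,\sigma^3_x)$ be the spin-$S$ operators at $x$ divided by $S$, and let $\tr$ be the normalized trace. For $S=\infty$, let $\sigma_x$ be a unit vector in $\R^3$, and let $\tr$ be the uniform average. Let $J$ be a symmetric probability distribution on $\Z^d$. On the torus $\Lambda=(\Z/N\Z)^d$, with $V=N^d$ and $J$ periodized, the pressure is
\begin{equation}
p(\beta,h)=\lim_{N\to\infty}\frac1V\log\tr\exp\Big(\frac\beta2\sum_{x,y\in\Lambda}J(x-y)\,\sigma_x\cdot\sigma_y+hM\Big),\qquad M=\sum_{x\in\Lambda}\sigma^3_x .
\end{equation}
The terms with $x=y$ are constants. The limit exists, and it is analytic in $h>0$ by the Lee--Yang theorem \cite{As,SF}. The magnetization, the spontaneous magnetization and the susceptibility are
\[
m(\beta,h)=\partial_hp(\beta,h),\qquad m_*(\beta)=\lim_{h\downarrow0}m(\beta,h),\qquad\chi(\beta)=\lim_{h\downarrow0}\frac{m(\beta,h)}h .
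\]
For a single spin we set
\[
\chi_0=\partial_h^2p(0,0)=\frac{S+1}{3S}\in[\tfrac13,1],\qquad\lambda_0=-\frac{\partial_h^4p(0,0)}{\chi_0^4}>0,\qquad b=\frac{\lambda_0}6 .
\]
For example, $b=1/3$ for $S=1/2$ and $b=9/5$ for $S=\infty$. Our main example of a coupling is
\begin{equation}\label{eq:J}
J(x)\propto(L^2+|x|^2)^{-(d+\alpha)/2},\qquad\alpha>0,\quad L\ge2 .
\end{equation}
Mean-field behavior is predicted for $d>2(\alpha\wedge2)$ \cite{FMN}.

For spins with one or two components, mean-field results were obtained from correlation inequalities and reflection positivity in \cite{A82,AF86,AF88,Fr}, and by the lace expansion in \cite{BHH,CS,HHS}. The recent general approach of Duminil-Copin, Markar, Panis and Slade \cite{DMPS} covers the spread-out Ising, XY and $|\varphi|^4$ models, again with at most two components. Renormalization group methods treat the $|\varphi|^4$ model with any number of components, but at weak coupling and for commuting fields; see, for example, \cite{BBS,Sl}.

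For classical Heisenberg spins, reflection positivity yields an ordered phase for many couplings \cite{FILS}, but it has not yielded the exponents. For the quantum ferromagnet it fails \cite{Sp}. The exponents of the quantum model are known on the complete graph \cite{BFU}.

\subsection{Main result}

We need $J$ to be a mixture of kernels that become flatter as the remaining weight decreases.

\begin{assumption}\label{ass}
There are $\kappa>2$, $\eps>0$ and probability distributions $A_t$ on $\Z^d$, $t\in[0,1)$, such that $J=\int_0^1A_t\,dt$. For each $T<1$ and all $N\ge N_0(T)$, the periodization of $A_t$ on $\Lambda$ is piecewise continuous in $t\in[0,T]$ and satisfies
\begin{equation}\label{eq:ass}
A_t(0)\le\eps(1-t)^\kappa,\qquad A_t(x-y)=\int f(x)f(y)\,\pi_t(df),
\end{equation}
where $\pi_t$ is a measure on functions $f:\Lambda\to[0,\infty)$.
\end{assumption}

The Appendix shows that \eqref{eq:J} satisfies this assumption when $d>2\alpha$, with $\kappa=d/\alpha$ and $\eps=C_{d,\alpha}L^{-d}$. All constants below, including those in $O(\cdot)$, depend only on $S$ and $\kappa$.

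\begin{theorem}\label{main}
Fix $S$ and $\kappa>2$. If Assumption~\ref{ass} holds with $\eps$ sufficiently small, there is a $\bc=\chi_0^{-1}+O(\eps)$ with the following properties.
\begin{enumerate}
\item[(i)] For $0\le\beta<\bc$, the pressure is analytic in $|h|<c(\bc-\beta)^{3/2}$, and
\[
\chi(\beta)=\frac{1+O(\eps)}{\bc-\beta},\qquad\partial_h^4p(\beta,0)=-(6b+O(\eps))\,\chi(\beta)^4 .
\]
\item[(ii)] Let $\beta\ge1/2$, $h>0$ and $m=m(\beta,h)$. If $m\le\eps^{1/6}$, then
\begin{equation}\label{eq:eos}
\big|h-(\bc-\beta)m-bm^3\big|\le C\eps^{1/3}\big(|\bc-\beta|\,m+m^3\big).
\end{equation}
\item[(iii)] We have $m_*(\beta)=0$ for $\beta\le\bc$ and $m_*(\beta)>0$ for all $\beta>\bc$. For all sufficiently small $h>0$ and $\beta-\bc>0$,
\[
m(\bc,h)=(1+O(\eps^{1/3}))\Big(\frac hb\Big)^{1/3},\qquad m_*(\beta)=(1+O(\eps^{1/3}))\Big(\frac{\beta-\bc}b\Big)^{1/2}.
\]
\item[(iv)] For $\beta\le\bc$ there is an infinite-volume state, a limit of zero-field torus Gibbs states whose couplings tend to $\beta J$ in $\ell^1$, for which $G(x)=\la\sigma_0\cdot\sigma_x\ra\ge0$ and
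\[
\sum_{x\in B}G(x)\le C(1+\eps|B|)^{1/\kappa}\qquad[B\subset\Z^d\text{ finite}].
\]
In particular, $\sum_xG(x)^2<\infty$.
\end{enumerate}
\end{theorem}

\begin{remark}
(a) For \eqref{eq:J} with $\alpha<2$, the theorem covers the whole predicted mean-field range $d>2\alpha$, including $d=1,2,3$. In that case (iv) gives $\sum_{|x|\le R}G(x)=O((R/L)^\alpha)$ for $R\ge L$, which is the size of the random-walk Green's function. For $d\ge5$ the theorem also covers couplings with finite variance, namely $2<\alpha<d/2$.

(b) Our proof resembles that of \cite{CS} in comparing the model with a mean-field reference whose mass is retuned to the true susceptibility. The remainder is then of lower order for $d>2\alpha$, and a forbidden-region argument with $L\gg1$, as in \cite{CS}, removes the a priori bound used to estimate it. Here the reference is the Curie--Weiss evolution, and we retune it at every scale. Writing $J$ as a mixture of spread-out kernels has a parallel in the appendix of \cite{CS}.

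(c) Switching on the couplings in order of their range is the method of Hutchcroft \cite{Hu} for long-range percolation. The resulting hierarchy is Polchinski's \cite{Po,BK}. That Lee--Yang zeros control cumulants goes back to Newman \cite{Ne}, and this was used for the hierarchical Ising model in \cite{HHW}. Our control of the first zero is inspired by the barrier method of \cite{MSS}. The main new ingredient is Lemma~\ref{lem:burgers}, a closed differential inequality for the magnetization at imaginary field.

(d) The proof needs a small parameter and a power-law tail, so it does not cover finite-range couplings. Unlike \cite{CS}, we do not obtain pointwise asymptotics of $G$.
\end{remark}

\subsection{Notation and the organization}

Until Section~\ref{sec:final}, we fix $T<1$ and $N\ge N_0(T)$, and $t$ ranges over $[0,T]$. All estimates are uniform in $T$ and $N$. Let $\eps_t=A_t(0)$ and
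\[
H_t=\frac\beta2\sum_{x,y}\int_0^tA_s(x-y)\,ds\;\sigma_x\cdot\sigma_y,\qquad P_t(h)=\frac1V\log\tr e^{H_t+hM}.
\]
Note that $M$ commutes with $H_t$. We write
\[
m_t=P_t',\qquad\chi_t=P_t''(0),\qquad\lambda_t=-P_t''''(0)/\chi_t^4,
\]
and let $\vartheta_t$ be the smallest $\theta>0$ with $\tr e^{H_t-i\theta M}=0$. We drop the index $t$ when it is fixed.

For $f:\Lambda\to\C^3$, let $\sigma(f)=\sum_xf(x)\cdot\sigma_x$. For scalar $f$, let $\sigma^i(f)=\sum_xf(x)\sigma^i_x$. Given times $0\le s_1\le\dots\le s_n\le1$ and fields $h_j:\Lambda\to\C^3$, let
\begin{equation}\label{eq:Z}
Z(h_1,\dots,h_n)=\tr\big[e^{s_1H}e^{\sigma(h_1)}e^{(s_2-s_1)H}\cdots e^{\sigma(h_n)}e^{(1-s_n)H}\big].
\end{equation}
We call the indices $j$ \emph{slots}. The cumulant $\la X_1;\dots;X_n\ra$ of operators $X_j$ placed at given times is $\partial_{u_1}\cdots\partial_{u_n}\log Z$ at $u=0$, with $e^{u_jX_j}$ in the corresponding slots and ties broken in a fixed order. A subscript $h$ means that $e^{hM}$ is also inserted.

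Differentiation in $t$ gives
\begin{equation}\label{eq:flow}
\partial_tP_t=\frac\beta2(m_t^2+\ell_t),\qquad\ell_t(h)=\frac1V\sum_{x,y,i}A_t(x-y)\la\sigma^i_x;\sigma^i_y\ra_h ,
\end{equation}
where the two spins are at the same time. By \eqref{eq:ass}, $A_t$ is positive semidefinite. Thus $A_t(x-y)$ is $\eps_t$ times an average over $k$ of $\cos(k\cdot x)\cos(k\cdot y)+\sin(k\cdot x)\sin(k\cdot y)$. For every bilinear form $Q$ on $\R^\Lambda$, therefore,
\begin{equation}\label{eq:boch}
\Big|\sum_{x,y}A_t(x-y)Q(\delta_x,\delta_y)\Big|\le2\eps_t\sup_{\|f\|_\infty\le1}|Q(f,f)| .
\end{equation}

Section~\ref{sec:pre} proves the Lee--Yang theorem we need and derives estimates that hold at all temperatures. Section~\ref{sec:proof} runs the bootstrap and proves Theorem~\ref{main}.

\section{Preliminaries}\label{sec:pre}

\subsection{Zeros of $Z$}

Let $\mathcal T=\{h\in\C^3:\Re h^3\ge|(\Im h^1,\Im h^2)|\}$. The next proposition is a version of the theorems in \cite{As,Du,SF}. The step on transpositions in its proof is the partial symmetrization of \cite{BBL}. We give the proof because we need several slots and complex transverse fields.

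\begin{proposition}\label{prop:LY}
Suppose that $h_j(x)\in\mathcal T$ for all $j$ and $x$, and that for some $j$ all $h_j(x)$ lie in the interior of $\mathcal T$. Then $Z\ne0$. Moreover, if $\sigma_x$ is inserted at any position in \eqref{eq:Z} and the trace is divided by $Z$, the resulting vector lies in $\mathcal T$.
\end{proposition}

\begin{proof}
First let $S<\infty$. Realize each spin as the symmetric part of $2S$ spins $\frac12$ with Pauli matrices $\tau_a$, so that $\sigma_x=(2S)^{-1}\sum_a\tau_a$. We have $\tau_a\cdot\tau_{a'}=2\mathsf P_{aa'}-1$, where $\mathsf P_{aa'}$ is the transposition. Hence, up to positive constants, $e^{sH}$ and the symmetrizing projection are limits of products of \emph{gates} $q+(1-q)\mathsf P_{aa'}$ with $q\in[0,1]$.

Let $\mathcal C=\{v\in\C^2\setminus\{0\}:|v_1|\ge|v_2|\}$, with interior $\mathcal C^\circ$. Call a tensor $\Psi$ \emph{stable} if $(\bigotimes_av_a)^{\mathsf T}\Psi\ne0$ whenever all $v_a\in\mathcal C^\circ$. Every product $\bigotimes_aw_a$ with $w_a\in\mathcal C$ is stable.

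\emph{Gates preserve stability.} Fix all but two of the $v_a$. We must show that if a bilinear form $Q$ has no zero on $\mathcal C^\circ\times\mathcal C^\circ$, then $Q(v,w)/Q(w,v)$ is never negative there. After applying the same element of $SU(1,1)$ to both arguments and rescaling, we may take $v=(1,z)$ and $w=(1,-z)$ with $|z|<1$. As a polynomial in $z$, $Q(v,w)=c(1-r_1z)(1-r_2z)$ with $|r_j|\le1$. Therefore
\[
\frac{Q(v,w)}{Q(w,v)}=\frac{1-r_1z}{1+r_1z}\cdot\frac{1-r_2z}{1+r_2z}.
\]
Both factors have positive real part, so the product is not negative. Gates also fix the coefficient of $\bigotimes_a(1,0)$. By Hurwitz's theorem, limits of products of gates preserve stability as well.

\emph{Fields preserve stability.} If $\dot v=(h\cdot\tau)v$, then
\[
\frac d{ds}\big(|v_1|^2-|v_2|^2\big)=2\big(\Re h^3|v|^2-\Im h^1\,v^*\tau^2v+\Im h^2\,v^*\tau^1v\big).
\]
Thus $e^{h\cdot\tau}$ preserves $\mathcal C^\circ$ for $h\in\mathcal T$, and it maps $\mathcal C$ into $\mathcal C^\circ$ for interior $h$. The same holds for its transpose, which only changes the sign of $h^2$.

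\emph{The trace.} By cyclicity, $Z$ is a positive multiple of the trace of a product $U$ whose leftmost factor is an interior slot. By the above, $\sum_{I,I'}U_{I,I'}z^Iw^{I'}$ has no zero in the closed unit polydisc, where $I,I'$ are the sets of down spins. If $c_0+c_1z+c_2w+c_3zw$ has no zero in the closed bidisc, then $|c_3|<|c_0|$, as one sees by setting $w=z$. Applying this Asano contraction to each pair $(z_a,w_a)$ shows that $\sum_IU_{I,I}z^I$ has no zero in the closed polydisc. Taking $z=1$ gives $Z\ne0$.

For the second claim, add a slot $e^{\eta M}$, $\eta>0$, at the position of $\sigma_x$ and cut the trace there. With all variables except $z_a$ equal to $1$, the last polynomial is $q_0+q_1z_a$ with $|q_1|<|q_0|$. The expectation of $\tau^3_a$ is $(q_0-q_1)/(q_0+q_1)$, which has positive real part. Letting $\eta\downarrow0$ gives $\Re\la\sigma^3_x\ra\ge0$.

Real transverse fields of either sign lie in $\mathcal T$. We may therefore conjugate the inserted $\sigma^3_x$ by such a field, which does not change $Z$. This replaces $\sigma^3_x$ by $\cosh\phi\,\sigma^3_x+i\sinh\phi\;n\cdot\sigma_x$, for any real $\phi$ and any transverse unit vector $n$. Hence $\la\sigma_x\ra\in\mathcal T$.

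For $S=\infty$, the function $Z$ depends only on $\sum_jh_j$. It is the locally uniform limit of the finite-$S$ functions \cite{Li}, so both claims follow from Hurwitz's theorem.
\end{proof}

\subsection{Basic properties of the magnetization}

We change coordinates by writing $h=(\xi^1,\xi^2,-i\xi^3)$ in every slot and at every site, and we denote the resulting function by $\tilde Z(\xi)$. Then $h\in\mathcal T$ if and only if $\Im\xi$ lies in the cone $\{v\in\R^3:v^3\ge|(v^1,v^2)|\}$.

A real direction $v=(v_j(x))$ is \emph{positive} if all its entries lie in this cone. We write $v\preceq w$ if $w-v$ is positive. Let $e_1,e_2,e_3$ be the standard basis of $\R^3$, and let $\be$ be the constant field $e_3$.

The function $\tilde Z$ is real for real $\xi$. Indeed, complex conjugation followed by a rotation by $\pi$ about the first axis fixes $H$, $\sigma^1$, $\sigma^2$ and $i\sigma^3$. For $S=\infty$, use the reflection of $\sigma^3$ instead of the rotation. Define
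\[
F_w=-\partial_w\log\tilde Z .
\]

\begin{lemma}\label{lem:pick}
Let $\xi$ be real with $\tilde Z(\xi)\ne0$, and let $v,w$ be positive. Then $u\mapsto\tilde Z(\xi+uv)$ has only real zeros. If $\rho$ is the distance from $0$ to the nearest one, there is a measure $\nu\ge0$ on $[-1/\rho,1/\rho]$ such that
\begin{equation}\label{eq:pick}
F_w(\xi+uv)=F_w(\xi)+\int\frac u{1-\omega u}\,\nu(d\omega).
\end{equation}
Consequently, at $\xi$,
\begin{equation}\label{eq:der}
\partial_vF_w\ge0,\qquad|\partial_v^kF_w|\le k!\,\rho^{1-k}\,\partial_vF_w,\qquad\rho^{-2}\le\partial_vF_v .
\end{equation}
\end{lemma}

\begin{proof}
By Duhamel's formula, $F_w$ is an average of terms in which spins are inserted inside the slots. So Proposition~\ref{prop:LY} gives $\tilde Z\ne0$ and $\Im F_w\ge0$ at $\xi+uv+i\eta\be$ for $\Im u\ge0$ and $\eta>0$. Let $\eta\downarrow0$ and use Hurwitz's theorem and the reality of $\tilde Z$. We find that the zeros are real and that $F_w(\xi+uv)$ is a Pick function, real and analytic on $(-\rho,\rho)$.

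Formula \eqref{eq:pick} is the standard representation of such a function \cite{Do}. It implies the first two bounds in \eqref{eq:der}. When $w=v$, a zero at $u_0$ gives $\nu$ an atom of mass at least $u_0^{-2}$, which proves the third.
\end{proof}

Apply the lemma to a single slot with field $\theta\be$, and set $\mu_t(\theta)=im_t(-i\theta)=F_{\be}/V$. This function is odd, so for some $\nu\ge0$ on $[-1/\vartheta,1/\vartheta]$,
\begin{equation}\label{eq:stielt}
\mu(\theta)=\int\frac{\theta\,\nu(d\omega)}{1-\omega^2\theta^2},\quad m(h)=\int\frac{h\,\nu(d\omega)}{1+\omega^2h^2},\quad\chi=\int d\nu,\quad\lambda\chi^4=6\int\omega^2d\nu .
\end{equation}
We have $\vartheta<\infty$, because an even entire function of exponential type without zeros is constant, whereas $\chi>0$. Hence $\mu$ is strictly convex on $(0,\vartheta)$ and has a pole at $\vartheta$.

\begin{lemma}\label{lem:cum}
At zero field, for arbitrary times and for fields $f_j:\Lambda\to\C^3$ with $|f_j(y)|\le1$,
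\begin{equation}\label{eq:cum}
|\la\sigma^i_x;\sigma(f_1);\dots;\sigma(f_k)\ra|\le C_k\,\chi\,\vartheta^{1-k}\qquad[k\ge1].
\end{equation}
Moreover, for any two times, $\la\sigma^i_x;\sigma^{i'}_y\ra=\delta_{ii'}\Gamma(x,y)$ with $\Gamma\ge0$ and $\sum_y\Gamma(x,y)=\chi$.
\end{lemma}

\begin{proof}
The second claim follows from rotation invariance, the first bound in \eqref{eq:der}, and the fact that $M$ commutes with $H$.

For the first claim, use slot $0$ for $\sigma^i_x$ and slots $1,\dots,k$ for the fields. Let $\theta=\vartheta/2$, and let $\mathcal B$ be the set of real $\xi$ with $\xi_0=0$ and $-\frac\theta k\be\preceq\xi_j\preceq\frac\theta k\be$ for $j\ge1$.

Suppose $\tilde Z\ne0$ on $u\mathcal B$ for some $u\in[0,1]$. By \eqref{eq:der}, each $F_w$ with $w$ positive is monotone on $u\mathcal B$. It therefore lies between its values at the largest and the smallest element of $u\mathcal B$. Those are uniform fields of total strength $\pm u\theta$, so
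\begin{equation}\label{eq:box}
|F_w|\le\mu(\theta)\sum_{j,y}w^3_j(y)\le\chi\vartheta\sum_{j,y}w_j^3(y)\qquad\text{on }u\mathcal B .
\end{equation}
Positive directions span all directions, so the gradient of $\log\tilde Z$ on $u\mathcal B$ is bounded uniformly in $u$. By continuity in $u$, $\tilde Z$ has no zero on $\mathcal B$, and \eqref{eq:box} holds there.

A real vector $r$ with $|r|\le1$ is the difference of $r+2e_3$ and $2e_3$, and both of these lie between $0$ and $4e_3$ in the cone order. By multilinearity it suffices to bound $\partial_{v_1}\cdots\partial_{v_k}F_w(0)$, where $v_j$ lives in slot $j$, $0\preceq v_j\preceq4\be$, and $w$ is a positive direction in slot $0$, supported at $x$, with $w^3(x)\le4$.

For $I\subset\{1,\dots,k\}$, let $v_I=\sum_{j\in I}v_j$. The point $uv_I$ lies in $\mathcal B$ for $|u|\le\rho':=\theta/(4k)$. By \eqref{eq:pick} and \eqref{eq:box},
\[
\partial_{v_I}F_w(0)\le\frac{F_w(\rho'v_I)-F_w(-\rho'v_I)}{2\rho'}\le C_k\chi .
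\]
Then \eqref{eq:der} gives $|\partial^k_{v_I}F_w(0)|\le C_k\chi\vartheta^{1-k}$. The polarization identity $k!\,\partial_{v_1}\cdots\partial_{v_k}=\sum_I(-1)^{k-|I|}\partial_{v_I}^k$ completes the proof.
\end{proof}

On the complete graph in infinite volume, the magnetization solves Burgers' equation. The next two lemmas bound the deviation from it, first at imaginary and then at real field.

\begin{lemma}\label{lem:burgers}
For $|\theta|<\vartheta_t$, with $\mu'=\partial_\theta\mu_t$,
\[
|\partial_t\mu_t-\beta\mu_t\mu'|\le8\beta\,\eps_t^{1/2}(\mu')^{3/2}.
\]
\end{lemma}

\begin{proof}
Use one slot with field $\theta\be$ and an adjacent slot with field zero. For $f\ge0$, consider the positive directions $v_0=fe_3$ and $v_\pm=f(e_3\pm e_1)$ in the second slot. By invariance under rotations about the third axis,
\[
\sum_i\la\sigma^i(f)^2\ra_{-i\theta}=-\mu^2\|f\|_1^2+\big(2\partial^2_{fe_1}-\partial^2_{fe_3}\big)\log\tilde Z .
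\]
The operator on the right equals $\partial_{v_+}^2+\partial_{v_-}^2-3\partial_{v_0}^2$. We integrate against $\frac\beta2\pi_t(df)$ and apply $-\partial_\theta$. Since $\int\|f\|_1^2\,d\pi_t=V$, we obtain
\begin{equation}\label{eq:exact}
\partial_t\mu-\beta\mu\mu'=\frac\beta{2V}\int\big(\partial_{v_+}^2+\partial_{v_-}^2-3\partial_{v_0}^2\big)F_{\be}\;\pi_t(df).
\end{equation}

Let $v=f\hat v$ be one of the three directions. Then $\partial_vF_{\be}=\partial_\theta F_v=\mu'\|f\|_1$. The kernel $\Gamma(x,y)=\partial_{\hat v\delta_y}F_{\hat v\delta_x}$ is symmetric, and it is nonnegative by \eqref{eq:der}. Since $\hat v\preceq2e_3$,
\[
\sum_y\Gamma(x,y)\le2\,\partial_{\be}F_{\hat v\delta_x}=2\mu' .
\]
Here the derivative along $\be$ in the second slot equals $\partial_\theta$, by cyclicity and because $M$ commutes with $H$. Schur's test now gives $\partial_vF_v\le2\mu'\|f\|_2^2$. By \eqref{eq:der},
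\[
|\partial_v^2F_{\be}|\le2(\partial_vF_v)^{1/2}\,\partial_vF_{\be}\le2\sqrt2\,(\mu')^{3/2}\|f\|_1\|f\|_2 .
\]
Finally, $\int\|f\|_2^2\,d\pi_t=V\eps_t$, so $\int\|f\|_1\|f\|_2\,d\pi_t\le V\eps_t^{1/2}$ by the Cauchy--Schwarz inequality. Inserting this in \eqref{eq:exact} proves the lemma, since $5\sqrt2<8$.
\end{proof}

\begin{lemma}\label{lem:real}
There is a $c_1=c_1(S)>0$ such that, if $h>0$ and $m_t(h)\le c_1$, then
\[
|\partial_tm_t-\beta m_t\partial_hm_t|\le C\beta\eps_t\,m_t/h^2 .
\]
\end{lemma}

\begin{proof}
Let $f$ be real with $\|f\|_\infty\le1$, and let $u\in\C$ with $|u|\le h/4$. Suppose first that $S<\infty$ and that $h\le h_0$ for a small constant $h_0(S)$. The Baker--Campbell--Hausdorff formula gives $e^{hM}e^{u\sigma^i(f)}=e^{\sigma(h')}$ with
\[
h'(x)=he_3+uf(x)e_i+O(h|u|),
\]
and this vector lies in the interior of $\mathcal T$. For $S=\infty$ the same holds for all $h$, without the error term.

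By Proposition~\ref{prop:LY}, the function
\[
\Phi(u)=V^{-1}\partial_h\log\tr\big[e^He^{hM}e^{u\sigma^i(f)}\big]
\]
is holomorphic for $|u|\le h/4$, with $\Re\Phi\ge0$ and $\Phi(0)=m(h)$. Carath\'eodory's inequality gives $|\Phi''(0)|\le64m/h^2$. By \eqref{eq:boch}, $|\ell'(h)|\le C\eps_tm/h^2$, and the claim follows from \eqref{eq:flow}.

It remains to show that $m(h)\le c_1$ forces $h\le h_0$ when $S<\infty$. The fully polarized vector maximizes both $H$ and $M$, so $P(h)-P(0)\ge h-\log(2S+1)$. By convexity, $m(h)\ge1/2$ for $h\ge2\log(2S+1)$. Also $m(h)/h$ is nonincreasing, by \eqref{eq:stielt}. Hence $m(h_0)$ is bounded below by a positive constant depending only on $S$, and we take $c_1$ smaller than that constant.
\end{proof}

\section{Proof of the main result}\label{sec:proof}

Call $(\beta,t)$ \emph{regular} if $0\le\beta\le2/\chi_0$ and $\chi_s(1-s)\le2$ for all $s\le t$. In that case
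\begin{equation}\label{eq:small}
\eps_s\le C\eps\chi_s^{-\kappa},\qquad\eps_s\chi_s^2\le4\eps(1-s)^{\kappa-2},\qquad\int_0^t\eps_s\chi_s^3\,ds\le C\eps .
\end{equation}
The last bound is where we need $\kappa>2$. The number $\vartheta_0$ depends only on $S$. We fix $a=a(S)>0$ and $c_*$ such that
\begin{equation}\label{eq:a}
\lambda_0a^2\le\tfrac18,\qquad a\le\tfrac12\vartheta_0\chi_0^{3/2},\qquad c_*=a/10 .
\end{equation}

Section~\ref{sec:assume} controls $\chi_t$ assuming a lower bound on the first zero. Section~\ref{sec:boot} proves that bound and locates the critical point. Section~\ref{sec:final} derives the equation of state.

\subsection{Bounds on $\chi_t$ assuming the bound on the first zero}\label{sec:assume}

\begin{proposition}\label{prop:assume}
Let $(\beta,t)$ be regular, and suppose that
\begin{equation}\label{eq:hyp}
\vartheta_s\ge c_*\chi_s^{-3/2}\qquad[s\le t].
\end{equation}
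If $\eps$ is small, then for $s\le t$ and all $x,y$,
\begin{gather}
\partial_s\chi_s^{-1}=-\beta(1+O(\eps)),\qquad\lambda_s=\lambda_0+O(\eps),\label{eq:chi}\\
\partial_\beta\chi_s^{-1}=-s+O(\eps),\qquad|\partial_s\la\sigma_x\cdot\sigma_y\ra|\le C\eps_s\chi_s^2 .\label{eq:beta}
\end{gather}
\end{proposition}

\begin{proof}
By \eqref{eq:boch}, \eqref{eq:cum} and \eqref{eq:hyp}, we have $|\ell''(0)|\le C\eps_s\chi^4$ and $|\ell''''(0)|\le C\eps_s\chi^7$. Also $\lambda\le C$, by \eqref{eq:stielt}. Expanding \eqref{eq:flow} in $h$ gives
\[
\partial_s\chi=\beta\chi^2+\tfrac\beta2\ell''(0),\qquad\partial_s(\lambda\chi^4)=4\beta\lambda\chi^5-\tfrac\beta2\ell''''(0).
\]
Hence $\partial_s\chi^{-1}=-\beta+O(\beta\eps_s\chi^2)$ and $\partial_s\lambda=O(\eps_s\chi^3)$. With \eqref{eq:small}, this proves \eqref{eq:chi}. It also shows that $\chi_s$ is nondecreasing and that
\begin{equation}\label{eq:factor}
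\exp\int_{s'}^s\beta\chi_u\,du=e^{O(\eps)}\frac{\chi_s}{\chi_{s'}},\qquad\beta\,ds\le2\chi^{-2}d\chi .
\end{equation}

For \eqref{eq:beta}, fix $x\ne y$ and let $W=\sigma_x\cdot\sigma_y$. Define
\[
N_j(s)=\sup|\la W;\sigma(f_1);\dots;\sigma(f_j)\ra| ,
\]
where the supremum is over all times and all $f_1,\dots,f_j:\Lambda\to\C^3$ bounded by $1$. Rotation invariance gives $N_1=0$. We claim that
\begin{equation}\label{eq:N}
N_j\le C_j\,\chi^{3j/2-1+\eta}\qquad[j\ge2]
\end{equation}
holds with $\eta=0$. It holds with $\eta=2$, as we see by expanding the cumulant of the product $W$ and using \eqref{eq:cum}. We will lower $\eta$ in finitely many steps.

Let $X_l=\sigma(f_l)$, and let $X_I$ denote the list $(X_l)_{l\in I}$. Duhamel's formula inserts $\partial_sH_s$ at a time $u\in[0,1]$. Expanding this product of two spins gives
\begin{multline}\label{eq:hier}
\partial_s\la W;X_1;\dots;X_j\ra=\beta\int_0^1du\sum_{z,z',i}A_s(z-z')\Big[\tfrac12\la W;X_1;\dots;X_j;\sigma^i_z;\sigma^i_{z'}\ra\\
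+\sum_{\emptyset\ne I\subset\{1,\dots,j\}}\la W;X_{I^c};\sigma^i_z\ra\,\la X_I;\sigma^i_{z'}\ra\Big],
\end{multline}
with $\sigma_z$ and $\sigma_{z'}$ at time $u$.

By \eqref{eq:boch}, the first term contributes at most $3\beta\eps_sN_{j+2}$. The term indexed by $I$ is $\beta\int du\,\la W;X_{I^c};\sigma(\psi)\ra$, where $\psi^i(z)=\sum_{z'}A_s(z-z')\la X_I;\sigma^i_{z'}\ra$. Lemma~\ref{lem:cum} gives $|\psi|\le\chi$ when $|I|=1$, and $|\psi|\le C\chi^{1+3(|I|-1)/2}$ otherwise. Therefore
\begin{equation}\label{eq:gron}
N_j(s)\le N_j(0)+\int_0^s\beta\Big[j\chi N_j+C_j\sum_{l=2}^{j-1}\chi^{1+3(j-l)/2}N_l+C\chi^{-\kappa}N_{j+2}\Big]ds' .
\end{equation}

Suppose that \eqref{eq:N} holds with $\eta$, and let $\eta'=\max\{0,\eta-(\kappa-2)/2\}$. We prove \eqref{eq:N} with $\eta'$ by induction on $j$. Use the new bound for $N_l$ with $l<j$, and the old bound for $N_{j+2}$. Then Gronwall's lemma and \eqref{eq:factor} give
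\[
N_j\le C_j\chi^j\Big[1+\int_{\chi_0}^{\chi}\big(\mathbf 1_{j\ge3}\,\zeta^{j/2-2+\eta'}+\zeta^{j/2-2+\eta'-(\kappa-2)/2}\big)d\zeta\Big]\le C_j\chi^{3j/2-1+\eta'}.
\]
For $j=2$, the last step uses the integrability of $\zeta^{-1-(\kappa-2)/2}$ at infinity. Repeating this argument proves \eqref{eq:N} with $\eta=0$. In particular, $N_2\le C\chi^2$ and $N_4\le C\chi^5$.

The case $j=0$ of \eqref{eq:hier} now gives the second bound in \eqref{eq:beta}. Next, let $w_s=\la W;M;M\ra$. This does not depend on the times, since $M$ commutes with $H$ and $W$. For $X_1=X_2=M$, each term with $|I|=1$ in \eqref{eq:hier} equals $\beta\chi w_s$, and the term with $|I|=2$ vanishes. Hence
\[
\partial_sw_s=2\beta\chi w_s+O(\eps_s\chi^5),\qquad\partial_s(w_s/\chi^2)=O(\eps_s\chi^3).
\]
The spins are independent at $s=0$, so $w_0=2\chi_0^2$. By \eqref{eq:small}, $w_s=(2+O(\eps))\chi_s^2$, uniformly in $x\ne y$. Finally,
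\[
\partial_\beta\chi_s=\frac12\sum_{y\ne0}\int_0^sA_u(y)\,du\;\la\sigma_0\cdot\sigma_y;M;M\ra=(s+O(\eps))\chi_s^2 ,
\]
which is the first bound in \eqref{eq:beta}.
\end{proof}

\subsection{Proof of the bound on the first zero}\label{sec:boot}

\begin{theorem}\label{thm:zero}
If $\eps$ is small and $(\beta,t)$ is regular, then $\vartheta_t\ge2c_*\chi_t^{-3/2}$. Consequently, \eqref{eq:chi} and \eqref{eq:beta} hold at every regular point.
\end{theorem}

\begin{proof}
Let $g_t=\vartheta_t\chi_t^{3/2}$. It suffices to verify three properties on the interval of regular times:
\begin{enumerate}
\item[(i)] $g_t$ is continuous.
\item[(ii)] $g_0\ge2c_*$.
\item[(iii)] If $g_s\ge c_*$ for all $s\le t$, then $g_t\ge2c_*$.
\end{enumerate}
Property (i) follows from Hurwitz's theorem, since all the zeros in $\theta$ are real. Property (ii) follows from \eqref{eq:a}.

\emph{Verification of} (iii). Proposition~\ref{prop:assume} applies on $[0,t]$. Let $t_0=0$ if $\chi_t\le400\chi_0$. Otherwise define $t_0$ by $\chi_{t_0}=\chi_t/400$. In both cases, \eqref{eq:chi} gives $\beta(t-t_0)\le800/\chi_t$. For $s\in[t_0,t]$, set
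\[
q_s=\frac1{2\chi_t}+\beta(t-s),\qquad\Theta_s=\max_{0\le\theta<\vartheta_s}\big(\theta-q_s\mu_s(\theta)\big).
\]
Here $q_s$ follows the Curie--Weiss evolution of an inverse susceptibility, tuned to the true value $\chi_t$ at the final time. By \eqref{eq:chi},
\begin{equation}\label{eq:gap}
\chi_s^{-1}-q_s=\frac{1+O(\eps)}{2\chi_t}\ge\frac1{3\chi_t}.
\end{equation}
Recall that $\mu_s$ is strictly convex, has slope $\chi_s$ at $0$, and has a pole at $\vartheta_s$. The maximum is therefore attained at the unique $\theta\in(0,\vartheta_s)$ with $\mu_s'(\theta)=1/q_s$. By the implicit function theorem, this point is continuous and piecewise $C^1$ in $s$. At this point, Lemma~\ref{lem:burgers} gives
\[
\frac{d\Theta_s}{ds}=\beta\mu_s-q_s\,\partial_s\mu_s\ge-8\beta\Big(\frac{\eps_s}{q_s}\Big)^{1/2}.
\]
For $s\in[t_0,t]$ we have $\eps_s\le4\eps\chi_s^{-2}\le C\eps\chi_t^{-2}$ and $q_s\ge1/(2\chi_t)$. Hence
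\begin{equation}\label{eq:loss}
\Theta_t\ge\Theta_{t_0}-C\eps^{1/2}\chi_t^{-3/2}.
\end{equation}

To bound $\Theta_{t_0}$ from below, take $\theta=\zeta/\chi_{t_0}$ with $\zeta=a\chi_t^{-1/2}$. Then $\theta\le\vartheta_{t_0}/2$. If $t_0=0$, this follows from \eqref{eq:a}. Otherwise $\theta=\frac12c_*\chi_{t_0}^{-3/2}$, and it follows from the hypothesis. By \eqref{eq:stielt} and $\lambda_{t_0}\le2\lambda_0$,
\[
\mu_{t_0}(\theta)\le\zeta+\tfrac49\lambda_0\chi_{t_0}\zeta^3 .
\]
Using \eqref{eq:gap}, $q_{t_0}\chi_{t_0}\le1$ and \eqref{eq:a}, we obtain
\[
\Theta_{t_0}\ge\frac\zeta{3\chi_t}-\frac49\lambda_0\zeta^3\ge\frac a4\chi_t^{-3/2}.
\]
Together with \eqref{eq:loss}, this gives $\vartheta_t\ge\Theta_t\ge\frac a5\chi_t^{-3/2}=2c_*\chi_t^{-3/2}$ for small $\eps$.
\end{proof}

We now determine which points are regular.

\begin{proposition}\label{prop:tune}
If $\eps$ is small, there is a $\beta^*=\beta^*(T,N)=\chi_0^{-1}+O(\eps)$ with the following property. If $t\le T$ and $0\le\beta\le\beta^*+(1-t)/4$, then $(\beta,t)$ is regular and
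\begin{equation}\label{eq:tune}
\chi_t^{-1}=\beta(1-t)+(\beta^*-\beta)(1+O(\eps))+O(\eps(1-t)).
\end{equation}
\end{proposition}

\begin{proof}
Let $r_t(\beta)=\chi_t^{-1}-\beta(1-t)$. At regular points, \eqref{eq:chi} and \eqref{eq:beta} give
\begin{equation}\label{eq:r}
\partial_tr_t=O(\eps),\qquad\partial_\beta r_t=-1+O(\eps).
\end{equation}
Let $[0,\beta^*]$ be the largest interval on which $(\beta,T)$ is regular and $r_T(\beta)\ge0$. It contains $0$, and it is closed by continuity.

On this interval the inequalities defining regularity are strict. Indeed, $0\le r_T=\chi_0^{-1}-\beta+O(\eps)$ gives $\beta<2/\chi_0$. If $\beta\le3/4$, then \eqref{eq:chi} and $\chi_0\le1$ give $\chi_t^{-1}\ge1-t$. If $\beta\ge3/4$, then \eqref{eq:r} gives $\chi_t^{-1}\ge(\frac34-C\eps)(1-t)$. By maximality, $r_T(\beta^*)=0$. Hence $\beta^*=\chi_0^{-1}+O(\eps)$ and $r_t(\beta^*)=O(\eps(1-t))$. Integrating \eqref{eq:r} in $\beta$ proves \eqref{eq:tune} for $\beta\le\beta^*$.

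Now fix $t$ and increase $\beta$ from $\beta^*$ to $\beta^*+(1-t)/4$. As long as $(\beta,t)$ stays regular, \eqref{eq:tune} holds for all $s\le t$. It gives $\chi_s^{-1}\ge(\frac34-C\eps)(1-s)$, which is again strict. Also $\beta<2/\chi_0$. So regularity persists on the whole interval.
\end{proof}

\subsection{Derivation of the equation of state}\label{sec:final}

Choose $T_n\uparrow1$ and $N_n\ge N_0(T_n)$ with $N_n\to\infty$, such that $\beta^*_n=\beta^*(T_n,N_n)$ converges. Call the limit $\bc$. Removing the couplings with $t>T_n$ changes the pressure by $O(\beta(1-T_n))$, so $P_{T_n}\to p$. By convexity, $m_{T_n}(h)\to m(\beta,h)$ for $h>0$. For the same reason, $m(\beta,h)$ is continuous in $\beta$ when $h>0$. Below, $o(1)$ refers to $n\to\infty$.

\begin{proof}[Proof of Theorem~\ref{main}(i)]
Let $\beta<\bc$. For large $n$, Proposition~\ref{prop:tune} gives $\chi_{T_n}^{-1}=(\bc-\beta)(1+O(\eps))+o(1)$. By Theorem~\ref{thm:zero} and \eqref{eq:stielt}, the functions $m_{T_n}$ are analytic and uniformly bounded in the disc $|h|<c(\bc-\beta)^{3/2}$. By Vitali's theorem their Taylor coefficients converge. The claim follows from \eqref{eq:chi}.
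\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(ii)]
Let $K=\eps^{-1/3}$ and $t=1-Km^2$. The hypothesis $m\le\eps^{1/6}$ means that $t\ge0$. Suppose first that
\begin{equation}\label{eq:cases}
\beta-\bc\le Km^2/5\qquad\text{or}\qquad t=0 .
\end{equation}
Then, for large $n$, we have \eqref{eq:tune} together with
\begin{equation}\label{eq:att}
\chi_t^{-1}\ge Km^2/2,\qquad\vartheta_t\ge c_*\chi_t^{-3/2},\qquad\lambda_t=6b+O(\eps).
\end{equation}
In the first case of \eqref{eq:cases}, these follow from Proposition~\ref{prop:tune} and Theorem~\ref{thm:zero}. In the second case they hold trivially for every $\beta$.

\emph{Scales beyond $t$.} Solve $\dot h_s=-\beta m_s(h_s)$ backwards from $h_{T_n}=h$, and let $\bar m_s=m_s(h_s)$. Then $\bar m_{T_n}=m+o(1)$. Take $n$ so large that $h\ge\beta(1-T_n)$. As long as $\bar m\in[m/2,2m]$ on $[s,T_n]$, we have $h_s\ge\beta(1-s)m/2$. Lemma~\ref{lem:real} then gives
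\[
\Big|\frac d{ds}\log\bar m_s\Big|\le\frac{C\beta\eps_s}{h_s^2}\le\frac{C\eps}{\beta m^2}.
\]
Since $1-t=Km^2$ and $\eps K$ is small, $\bar m_s$ stays in $[m/2,2m]$ down to $s=t$. Moreover, $\bar m_s=m(1+O(\eps K/\beta))+o(1)$ on $[t,T_n]$. Integrating the equation for $h_s$ gives
\begin{equation}\label{eq:far}
h_t=h+\beta(1-t)m+O(\eps K^2m^3)+o(1).
\end{equation}

\emph{Scales up to $t$.} By \eqref{eq:stielt} and \eqref{eq:att},
\[
m_t(\vartheta_t)\ge\tfrac12\chi_t\vartheta_t\ge cK^{1/2}m>\bar m_t .
\]
So $h_t<\vartheta_t$. Using \eqref{eq:stielt} again, we get $\chi_th_t\le2\bar m_t$, and thus $(h_t/\vartheta_t)^2\le C\chi_tm^2\le C/K$. Now \eqref{eq:stielt} yields
\[
\chi_th_t=\bar m_t(1+O(1/K)),\qquad\chi_th_t-\bar m_t=\tfrac16\lambda_t\chi_t^4h_t^3(1+O(1/K)).
\]
Therefore
\begin{equation}\label{eq:near}
h_t=\chi_t^{-1}\bar m_t+bm^3+O\big((K^{-1}+\eps K)m^3\big)+o(1).
\end{equation}

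We equate \eqref{eq:far} and \eqref{eq:near} and insert \eqref{eq:tune}. The terms $\beta(1-t)m$ cancel. Letting $n\to\infty$, we arrive at
\[
h=(\bc-\beta)m+bm^3+O\big(\eps K|\bc-\beta|m\big)+O\big((K^{-1}+\eps K^2)m^3\big).
\]
This is \eqref{eq:eos}.

It remains to exclude the failure of \eqref{eq:cases}, that is, $Km^2<\min\{1,5(\beta-\bc)\}$. The magnetization is continuous in $h>0$ and tends to $1$ as $h\to\infty$. We could therefore increase $h$ until $Km^2=\min\{1,5(\beta-\bc)\}$. At that field \eqref{eq:cases} holds and $\beta-\bc\ge Km^2/5$. Then \eqref{eq:eos} gives $h\le(2b-K/10)m^3<0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(iii)]
For $\beta<\bc$, part (i) gives $m_*(\beta)=0$. Fix $m'\in(0,\eps^{1/6}]$. For $\frac12\le\beta<\bc$, the magnetization takes the value $m'$ at some field, and by \eqref{eq:eos} that field is at least $h'=b(m')^3/2$. Thus $m(\beta,h')\le m'$. Letting $\beta\uparrow\bc$ gives $m(\bc,h')\le m'$. Since $m'$ is arbitrary, $m_*(\bc)=0$. The formula for $m(\bc,h)$ now follows from \eqref{eq:eos}.

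For $\beta>\bc$ and $h>0$, \eqref{eq:eos} shows that either $m>\eps^{1/6}$ or $m^2\ge(\beta-\bc)/(2b)$. Hence $m_*(\beta)>0$. Finally, fix $h>0$ with $m(\bc,h)<\eps^{1/6}$. By continuity, the same inequality holds for $\beta$ slightly above $\bc$. For such $\beta$ we let $h\downarrow0$ in \eqref{eq:eos} and divide by $m_*(\beta)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(iv)]
Take a subsequential limit of the Gibbs states of $H_{T_n}$ at inverse temperature $\min\{\beta,\beta_n^*\}$. These parameters are regular. By Lemma~\ref{lem:cum}, at each $t$ the correlations $\la\sigma_0\cdot\sigma_x\ra$ are nonnegative and sum to $3\chi_t\le6/(1-t)$. By \eqref{eq:beta} and \eqref{eq:small}, each of them changes by at most $C\eps(1-t)^{\kappa-1}$ between $t$ and $T_n$. Hence
\[
\sum_{x\in B}G(x)\le\frac6{1-t}+C\eps|B|(1-t)^{\kappa-1}.
\]
Choosing $1-t=(1+\eps|B|)^{-1/\kappa}$ gives the stated bound. In particular, the $k$th largest value of $G$ is $O(k^{1/\kappa-1})$, which is square-summable because $\kappa>2$.
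\end{proof}

\section*{Appendix: Verification of Assumption~\ref{ass}}

Let $J$ be as in \eqref{eq:J} with $d>2\alpha$. Constants here depend on $d$ and $\alpha$. Define
\[
z_r=\sum_{x\in\Z^d}e^{-|x|^2/r^2}\asymp(1\vee r)^d,\qquad U_r(x)=z_r^{-1}e^{-|x|^2/r^2}.
\]
The Gamma integral gives $J=\int_0^\infty U_r\,w(dr)$, where $w$ is the probability measure with density proportional to $z_re^{-L^2/r^2}r^{-d-\alpha-1}$. Its normalizing constant is of order $L^{-\alpha}$. Hence $w((r,\infty))\asymp(L/r)^\alpha$ for $r\ge L$, and $t_1=w((0,L])$ is bounded away from $0$ and $1$.

For $t\le t_1$, let $A_t=t_1^{-1}\int_0^LU_r\,w(dr)$. Then $A_t(0)\le J(0)/t_1\le CL^{-d}$. For $t>t_1$, let $A_t=U_{r(t)}$, where $w((r(t),\infty))=1-t$. Then $A_t(0)\le Cr(t)^{-d}\le CL^{-d}(1-t)^{d/\alpha}$. By construction, $J=\int_0^1A_t\,dt$.

For $t\le T$ and large $N$, periodization at most doubles $A_t(0)$. This proves the first part of \eqref{eq:ass}, with $\kappa=d/\alpha$ and $\eps=CL^{-d}$. The second part follows from the identity
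\[
\sum_{n\in\Z^d}e^{-|x-y+Nn|^2/r^2}=c_r\int_{[0,N)^d}f_u(x)f_u(y)\,du,\qquad f_u(x)=\sum_{n\in\Z^d}e^{-2|x+Nn-u|^2/r^2},
\]
where $c_r>0$.

\end{document}
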